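\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\n}{\mathbf{n}}
\newcommand{\tv}{\boldsymbol{\tau}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bo}{\mathbf{o}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\area}{\mathcal{A}}
\newcommand{\rr}{\mathrm{R}}
\newcommand{\lf}{\mathrm{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Concavity and exact solutions in the moving sofa problem with unequal widths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The moving sofa problem asks for the largest planar shape that can be carried around a corner in a hallway. Baek proved that Gerver's shape is optimal when two arms of equal width meet at a right angle. We solve the problem for arms of arbitrary widths meeting at any right or obtuse angle. The optimal shape is unique, and is characterized by an explicit piecewise linear system of differential equations with at most five switching angles. The main new tool is that the area itself is a concave function of the rotation path, on a convex set of paths containing every local maximum. For a right angle and a width ratio $w\ge 2.66\ldots$ the solution has a closed form. Its area is $w(1+\alpha^2/2)$, where $\sin\alpha-\alpha\cos\alpha=1/w$.
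\end{abstract}

\section{Introduction}

\subsection{Background: the moving sofa problem}

In 1966 Moser \cite{moser} asked how large a planar shape can be if it is to pass around a right-angled corner in a hallway of width $1$. Hammersley \cite{hammersley} found a shape of area $\frac\pi2+\frac2\pi$, and Gerver \cite{gerver} improved this to $2.2195\ldots$. Gerver's guiding principle was that an optimal shape is \textbf{balanced}: in each position, the two walls of an arm touch it along equal lengths. Romik \cite{romik} recast this principle as a family of differential equations for the path of the inner corner. Kallus and Romik \cite{kallus-romik} proved the upper bound $2.37$, and in 2024 Baek \cite{baek}, building on \cite{baek-conditional}, proved that Gerver's shape is optimal. The geometric properties of Gerver's shape used in that proof were recently certified by Trela \cite{trela}.

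Moser's corner belongs to a two-parameter family, and the question makes sense for each member:

\begin{quote}
\textit{A hallway of width $1$ turns through an angle $\omega$ and continues with width $w$. Which shape of maximal area can pass from one arm to the other?}
\end{quote}

For $w=1$ and various angles, He \cite{he} has computed candidate shapes numerically. Rectangular sofas are studied by Mushkarov and Nikolov \cite{mushkarov-nikolov}. To our knowledge, the optimal shape has not been found for any $w\neq1$. Baek's proof does not supply it, since his upper bound is built around a solution known in advance. With unequal arms there is no such candidate and no symmetry, and the pattern of contacts changes with $w$.

\subsection{Main result: hallways of arbitrary widths}

By scaling we may assume that $w\ge1$. Fix $0<\omega\le\pi/2$, so that the interior angle $\pi-\omega$ is right or obtuse. Denote
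$$
\n_\theta=(\sin\theta,\cos\theta),\qquad \tv_\theta=(\cos\theta,-\sin\theta).
$$
The hallway is the union of its narrow and wide arms,
$$
\{0\le \p\cdot\n_0\le1,\ \p\cdot\n_\omega\le w\}\quad\text{and}\quad
\{0\le \p\cdot\n_\omega\le w,\ \p\cdot\n_0\le 1\}.
$$
A \textbf{sofa} is a compact connected set that can be moved from the first arm into the second by a continuous rigid motion inside the hallway. No assumption is made about the direction or amount of rotation.

\begin{thm}\label{thm:main}
For every $w\ge1$ and $0<\omega\le\pi/2$ there is a sofa of maximal area, and it is unique up to rigid motions. It is the shape $K\setminus N$ determined by the unique balanced cap $K$, as defined in Sections~\ref{sec:caps} and~\ref{sec:balance}. Its boundary consists of finitely many analytic arcs, and its boundary and area are given by the equations of Theorem~\ref{thm:odes}.
\end{thm}

In general the switching angles in Theorem~\ref{thm:odes} solve transcendental equations, as they do for Gerver's shape. For a right angle and a sufficiently wide second arm, everything is explicit in terms of one angle. Let $\alpha_*=1.08\ldots$ be the root in $(0,\pi/2)$ of
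$$
\alpha-\sin\alpha=(1-\cos\alpha)(\sin\alpha-\alpha\cos\alpha),
$$
and let $w_*=1/(\sin\alpha_*-\alpha_*\cos\alpha_*)=2.66\ldots$.

\begin{thm}\label{thm:closed}
Let $\omega=\pi/2$ and $w\ge w_*$, and define $\alpha\in(0,\pi/2)$ by $\sin\alpha-\alpha\cos\alpha=1/w$. The maximal area of a sofa is
$$
w\left(1+\frac{\alpha^2}{2}\right).
$$
The optimal shape is bounded by three horizontal segments and the three curves
\begin{equation}\label{eq:closed}
\begin{aligned}
\bA(t)&=(0,1)+(\cot\alpha+\alpha-u)\,\n_t+\tv_t,\\
\bC(t)&=(0,1)-w\,\n_t-wu\,\tv_t,\\
\x(t)&=(0,1)+(\cot\alpha+\alpha-u-w)\,\n_t+(1-wu)\,\tv_t,
\end{aligned}
\end{equation}
where $u=\pi/2-t$ ranges over $[0,\alpha]$.
\end{thm}

The two ends of this shape are involutes of concentric circles whose radii are the two widths. For $w=3$ its area is $4.613\ldots$, and as $w\to\infty$ the area is $w+\frac12(9w)^{1/3}+O(w^{-1/3})$. At $w=1$, outside its range of validity, the formula would give $1+\pi^2/8$, which is the conditional upper bound of \cite{baek-conditional}.

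\subsection{Additional results}

Two general facts about the area functional lie behind these theorems.

\begin{itemize}
\item The area is a \emph{concave} function of the rotation path, on a convex set of paths defined by simple monotonicity conditions (Theorem~\ref{thm:concave}). Baek proved concavity for a quadratic upper bound. Here it holds for the area itself, whatever the pattern of contacts, so no candidate is needed.

\item Every local maximum is regular, balanced, and lies in this convex set. Hence the functional has exactly one local maximum, up to translation (Theorem~\ref{thm:unique}). This addresses Romik's questions \cite{romik} about other locally optimal shapes and about the assumption that the path is well-behaved.
\end{itemize}

For $w=1$ and $\omega=\pi/2$ the optimal shape is Gerver's, by Baek's theorem. We do not use that theorem, but we do use several ideas from \cite{baek}: the decomposition into a cap and a niche, the derivation of monotonicity from a differential inequality, and the comparison of the upper and lower boundaries edge by edge, which gives both balance and connectedness. Our quadratic form $E$ is the one that appears there through Mamikon's theorem.

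\section{Caps, rotation paths and contact paths}\label{sec:caps}

We write $s=\sin\omega$ and $c=\cos\omega$, denote area by $|\cdot|$, and let $z^\pm=\max(\pm z,0)$. The coordinates of a point $\p$ are $(p_1,p_2)$, and the line $p_2=0$ is the \textbf{floor}. Note that $\n_\theta'=\tv_\theta$, $\tv_\theta'=-\n_\theta$ and $\tv_\theta\cdot\n_\phi=\sin(\phi-\theta)$.

We keep the sofa fixed and move the hallway. Its outer normals are then $\n_{t-\omega}$ for the narrow arm, on the left, and $\n_t$ for the wide arm, on the right. Initially $t=\omega$.

A \textbf{cap} is a compact convex set with nonempty interior of the form
$$
K=\{\p: p_2\ge0,\ \p\cdot\n_\theta\le h(\theta)\text{ for }|\theta|\le\omega\},
$$
where $h(\theta)=\max_K\p\cdot\n_\theta$ is its support function and $h(0)=1$. The endpoints of its base are its \textbf{tips}. Let $\sigma$ be the length measure of its upper boundary, indexed by the normal angle $\theta\in[-\omega,\omega]$. Then $\sigma=h''+h$ on $(-\omega,\omega)$, and integration by parts gives
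\begin{equation}\label{eq:caparea}
2|K|=\int h\,d\sigma=\int_{-\omega}^{\omega}(h^2-h'^2)\,d\theta+\big(h(\omega)^2+h(-\omega)^2\big)\cot\omega .
\end{equation}

For $0\le t\le\omega$, place the hallway so that both outer walls touch $K$. The region behind its inner walls is the open \textbf{wedge} $W_t=\{\psi_\rr>0,\ \psi_\lf>0\}$, where
$$
\psi_\rr(t,\p)=h(t)-w-\p\cdot\n_t,\qquad \psi_\lf(t,\p)=h(t-\omega)-1-\p\cdot\n_{t-\omega}.
$$
The apex $\x(t)$ of the wedge traces the \textbf{rotation path}, which depends affinely on $h$. We refer to the two sides of $W_t$ as its right and left \textbf{walls}. Put
$$
U=\bigcup_{0\le t\le\omega}W_t,\qquad N=U\cap\{p_2\ge0\},\qquad \area(K)=|K|-|N|.
$$
The set $N$ is the \textbf{niche}. We write $\ell(K)$ and $\ell(N)$ for the lengths of the intersections of $K$ and $N$ with the floor.

A wedge that contains a point contains every point vertically below it. Both $W_0$ and $W_\omega$ lie below the floor. Moreover:
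\begin{equation}\label{eq:shadow}
\parbox{0.85\textwidth}{If a compact set $S\subset\{p_2\le1\}$ has support function $h$ on $[-\omega,\omega]$, then every point of $N$ has abscissa between the least and greatest abscissae of $S$.}
\end{equation}
Indeed, if $X$ is the greatest abscissa, then $h(t)-w\le X\sin t$, and similarly on the left.

The functional $\area$ is upper semicontinuous, since $U$ is a union of open sets. Also $|K|\le\ell(K)$, while the area of $W_{\omega/2}$ above the floor grows quadratically with $\ell(K)$. The supremum of $\area$ is positive by Lemma~\ref{lem:lower} below. By Blaschke's selection theorem, $\area$ therefore attains a maximum, which we denote by $M$.

Wherever $h$ is differentiable, the outer walls touch $K$ at
$$
\bA(t)=h(t)\n_t+h'(t)\tv_t,\qquad \bC(t)=h(t-\omega)\n_{t-\omega}+h'(t-\omega)\tv_{t-\omega}.
$$
The envelopes of the inner walls are $\bB=\bA-w\n_t$ and $\bD=\bC-\n_{t-\omega}$. Thus if $\psi_\rr(\cdot,\p)$ and its derivative vanish at $t$, then $\p=\bB(t)$, and similarly for $\psi_\lf$ and $\bD$. Define $F(t)$ and $G(t)$ by
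$$
\bB=\x+F\tv_t,\qquad \bD=\x-G\tv_{t-\omega}.
$$
Differentiating the equations of the two walls gives
\begin{equation}\label{eq:velocity}
\x'=(G\tv_t+F\tv_{t-\omega})/s,
\end{equation}
and comparing heights gives
\begin{equation}\label{eq:height}
x_2=A_2-w\cos t+F\sin t=C_2-\cos(\omega-t)+G\sin(\omega-t).
\end{equation}

Let $\rho_\rr(t)$ and $\rho_\lf(t)$ be the densities of the absolutely continuous part of $\sigma$ at $\theta=t$ and $\theta=t-\omega$. If $\sigma$ is absolutely continuous away from $0$, then $\bB'=(\rho_\rr-w)\tv_t$ and $\bD'=(\rho_\lf-1)\tv_{t-\omega}$, so
\begin{equation}\label{eq:ode}
F'=\rho_\rr-w-\frac{G+cF}{s},\qquad G'=1-\rho_\lf+\frac{F+cG}{s}.
\end{equation}
Finally, $\bA-\bC$ is a nonnegative combination of the vectors $\tv_\theta$ with $t-\omega\le\theta\le t$. Its inner products with $\tv_{t-\omega}$ and $\tv_t$ are therefore nonnegative, that is,
\begin{equation}\label{eq:arms}
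G+cF+ws\ge0,\qquad F+cG+s\ge0 .
\end{equation}

\section{The balance equations}\label{sec:balance}

Call a point \textbf{exposed} if it lies on or above the floor and outside $U$. Define
\begin{gather*}
I=\{t:\x(t)\text{ is exposed}\},\\
J_\rr=\{t:\bB(t)\text{ is exposed},\ F(t)\ge0\},\qquad
J_\lf=\{t:\bD(t)\text{ is exposed},\ G(t)\ge0\}.
\end{gather*}
On each of these sets $x_2\ge0$. Let $\mu$ be the measure on $[-\omega,\omega]$ whose densities at $\theta=t$ and at $\theta=t-\omega$ are, respectively,
$$
\frac{|G|}{s}\one_I+(w-\rho_\rr)^+\one_{J_\rr}\qquad\text{and}\qquad
\frac{|F|}{s}\one_I+(1-\rho_\lf)^+\one_{J_\lf}.
$$
It measures contact with the inner walls. We call $K$ \textbf{balanced} if $\sigma=\mu$ on $[-\omega,\omega]\setminus\{0\}$. Local maxima of $\area$ are understood with respect to the Hausdorff metric on caps.

\begin{lem}\label{lem:variation}
If $K$ is a local maximum of $\area$, then $\sigma\le\mu+(\ell(K)-\ell(N))\,\delta_0$, where $\delta_0$ is the unit mass at $\theta=0$.
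\end{lem}

\begin{proof}
Let $\phi>0$ be a $C^2$ function on $[-\omega,\omega]$. Replace $h$ by $h+\eps\phi$ and raise the floor to height $\eps\phi(0)$. Denote the resulting intersection of half-planes by $K_\eps$ and the resulting union of wedges by $U_\eps$. We claim that for small $\eps>0$,
\begin{equation}\label{eq:compare}
|K_\eps|-|U_\eps\cap\{p_2\ge\eps\phi(0)\}|\le\area(K).
\end{equation}
Passing to the true support function of $K_\eps$ only shrinks the wedges. If the height of $K_\eps$ is less than $1$, lower its floor until the height is $1$. The added layer is bounded by the supporting lines with normals $\n_{\pm\omega}$. These are at least as steep as any wall, so by \eqref{eq:shadow} the layer contains the added part of the niche. The left side of \eqref{eq:compare} has therefore not decreased, and we have reached a translate of a cap close to $K$. This proves the claim.

Aleksandrov's variational lemma \cite[Lemma 7.5.3]{schneider} states that the derivative of the area of an intersection of half-planes, under a continuous perturbation of its support function, is the integral of the perturbation against the length measure. Hence
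$$
|K_\eps|=|K|+\eps\Big(\int\phi\,d\sigma-\phi(0)\ell(K)\Big)+o(\eps).
$$
Also $|U\cap\{p_2\ge\eps\phi(0)\}|=|N|-\eps\phi(0)\ell(N)+o(\eps)$. It remains to show that the set $Z_\eps=(U_\eps\setminus U)\cap\{p_2>\eps\phi(0)\}$ has area at most $\eps\int\phi\,d\mu+o(\eps)$.

Let $\p\in Z_\eps$. There is $e\in[0,\eps)$ such that $\p\notin U_e$ and $\p$ lies on the boundary of a wedge formed from $h+e\phi$. Its parameter $t$ is in $(0,\omega)$, because $p_2>e\phi(0)$. There are three possibilities.

First, $\p$ may be the apex. Then $\p=\x(t)+e\bv(t)$, where $\bv\cdot\n_t=\phi(t)$ and $\bv\cdot\n_{t-\omega}=\phi(t-\omega)$. By \eqref{eq:velocity}, the Jacobian of this map of $(t,e)$ is $|G\phi(t)+F\phi(t-\omega)|/s+O(e)$.

Second, $\p$ may lie in the interior of the right wall. Then $\psi_\rr(\cdot,\p)+e\phi$ has a local maximum $0$ at $t$. Since $h''+h\ge0$, it follows that $h'(t)$ exists, that $h'(t')-h'(t)=O(|t'-t|)$, and that
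$$
\p=\bB(t)+e\big(\phi(t)\n_t+\phi'(t)\tv_t\big).
$$
The set of points at which $h'$ has this property is a countable union of sets on which $h'$ is Lipschitz, so the area formula applies \cite[3.1.8, 3.2.5]{federer}. By the second derivative test, the Jacobian at almost every such $t$ is $\phi(t)(w-\rho_\rr)^++O(e)$.

The third possibility, the left wall, is analogous. If a given $t$ occurs in one of these three cases for arbitrarily small $e$, then it belongs to $I$, $J_\rr$ or $J_\lf$, respectively, since being exposed is a closed condition. The Jacobians are bounded, so the area formula and the reverse Fatou lemma give the required estimate.
\end{proof}

This inequality forces the rotation path to be monotone. Let $t_*$ be the first time with $x_2(t_*)\ge0$. It exists, and $x_2(t_*)=0$, because $x_2(0)=1-w\le0$ and $x_2(\omega)=0$.

\begin{lem}\label{lem:monotone}
Suppose that $\sigma\le\mu$ away from $0$. Then $F$ and $G$ are Lipschitz, $F$ is nonincreasing and positive on $[0,\omega)$, and $G$ is nondecreasing. Moreover $t_*<\omega$, and on $[t_*,\omega]$ we have $G\ge0$, $G'\ge\frac12$ and $F'\le-\frac w2$. The set $I$ has positive measure.
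\end{lem}

\begin{proof}
Away from $0$ the measure $\sigma$ has a bounded density. So $F$ and $G$ are Lipschitz, \eqref{eq:ode} holds, and $\bC(0)$ and $\bA(\omega)$ are the tips. Statements about derivatives below hold almost everywhere.

Where $x_2<0$ we have $\rho_\rr=\rho_\lf=0$, and hence $F'\le0\le G'$ by \eqref{eq:arms}. In particular $C_2(t_*)=0$, so $t_*<\omega$. By \eqref{eq:height},
$$
G(t_*)=\cot(\omega-t_*)\ge0,\qquad F(\omega)=wc/s\ge0.
$$
Where $x_2\ge0$, equation \eqref{eq:height} and the bounds $A_2,C_2\le1$ give
$$
F^-\le\tan\tfrac t2,\qquad G^-\le\tan\tfrac{\omega-t}2 .
$$
If $G<0$ then $\rho_\lf\le|F|/s$, and if $F<0$ then $\rho_\rr\le|G|/s$. Thus
\begin{equation}\label{eq:two}
G<0\ \Rightarrow\ G'\ge1-\frac{2F^-+cG^-}{s},\qquad
F<0\ \Rightarrow\ F'\le-w+\frac{2G^-+cF^-}{s}.
\end{equation}
We also have
\begin{equation}\label{eq:tan}
2\tan\tfrac t2+c\tan\tfrac{\omega-t}2\le s\qquad(0\le t\le\omega/2).
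\end{equation}
Indeed, the left side is convex, the case $t=0$ is clear, and the case $t=\omega/2$ is equivalent to $\cos(\omega/2)\ge\frac12$.

It follows that for $t\le\omega/2$, $G<0$ implies $G'\ge0$. Hence $G\ge0$ for $t_*\le t\le\omega/2$. Next, $F<0$ always implies $F'\le0$. We need only check this where $x_2\ge0$. For $t\le\omega/2$ it follows from \eqref{eq:two} with $G^-=0$, and for $t\ge\omega/2$ it follows from \eqref{eq:two} and \eqref{eq:tan} with $t$ replaced by $\omega-t$. As $F(\omega)\ge0$, we conclude that $F\ge0$ everywhere. Now \eqref{eq:two} with $F^-=0$ shows that $G\ge0$ on all of $[t_*,\omega]$.

On that interval $\rho_\rr\le\max\big(\frac Gs,\frac12(w+\frac Gs)\big)$ and $\rho_\lf\le\max\big(\frac Fs,\frac12(1+\frac Fs)\big)$. Substituting in \eqref{eq:ode} gives $F'\le-\frac w2$ and $G'\ge\frac12$. Finally, if $I$ were null, then $\rho_\lf\le\frac12$, contradicting $1=C_2(\omega)=\int_0^\omega\rho_\lf\sin(\omega-t)\,dt$.
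\end{proof}

Write $N=\{0\le p_2<H(p_1)\}$, where $H\ge0$ is the continuous height function of the niche.

\begin{lem}\label{lem:niche}
Under the same hypothesis, $I$ is an interval $[t_0,t_1]$. From left to right, the graph of $H$ over $\{H>0\}$ consists of a convex increasing \textbf{left tail} made of points $\bD(t)$ with $t\ge t_0$, the strictly concave \textbf{core} $\x(I)$, and a convex decreasing \textbf{right tail} made of points $\bB(t)$ with $t\le t_1$. The left tail is absent exactly when $t_0=t_*$, and the right tail exactly when $t_1=\omega$.

The measures $(1-\rho_\lf)^+\one_{J_\lf}dt$ and $(w-\rho_\rr)^+\one_{J_\rr}dt$ are the length measures of the two tails. In particular, $\int\cos\theta\,d\mu=\ell(N)$.
\end{lem}

\begin{proof}
Wedges with $t<t_*$ lie below the floor. On $(t_*,\omega)$ the functions $F$ and $G$ are positive and $G/F$ increases. By \eqref{eq:velocity}, $\x'$ points to the right and turns strictly clockwise. Thus $\Gamma=\x([t_*,\omega])$ is a strictly concave graph with both ends on the floor, and the region under it lies in $N$. Both walls of $W_t$ leave $\x(t)$ into this region.

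If the right wall of $W_t$ meets $\Gamma$ again, at $\x(t'')$, then $W_t$ contains $\x(t')$ for all $t'>t''$, and for no other $t'>t$. It also contains the entire right wall of each such $W_{t'}$. If there is no second intersection, then $W_t$ contains no later point of $\Gamma$. The same holds for left walls and earlier times. Hence $I$ is an interval $[t_0,t_1]$. An exposed point of positive height in the interior of a right wall lies at or beyond the second intersection. It is therefore at or to the right of $\x(t_1)$, and its wall has $t\le t_1$. The corresponding statement holds on the left.

Every point of the graph of $H$ of positive height is exposed and lies on the boundary of a wedge. To the right of $\x(t_1)$ it must lie in the interior of a right wall. That wall supports the graph locally from below, so the graph is convex and decreasing there. The parameter of the wall is a local maximum of $\psi_\rr$, so the point is $\bB(t)$ with $t\in J_\rr$.

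Conversely, let $t\in J_\rr$. Then $\psi_\rr(\cdot,\bB(t))$ has a local maximum at $t$, so $\rho_\rr\le w$ almost everywhere on $J_\rr$. If $B_2(t)>0$, then $\bB(t)$ is on the right tail and $\n_t$ is a normal there. This determines $t$, except at countably many corners. Almost everywhere on $\{B_2=0\}$ we have $0=B_2'=(w-\rho_\rr)\sin t$. Since $|\bB'|=|w-\rho_\rr|$, the area formula identifies the length measure of the right tail. The left tail is treated in the same way. Adding the horizontal extents of the tails and the core, and using \eqref{eq:velocity}, gives the last assertion.
\end{proof}

We can now state the equations of the optimal shape. For $w=1$ and $\omega=\pi/2$ they reduce to those of \cite{romik}.

\begin{thm}\label{thm:odes}
Every local maximum of $\area$ is balanced.

If $K$ is balanced, then its core is $\x(I)$ with $I=[t_0,t_1]$, and its tails are $\bB(J_\rr)$ and $\bD(J_\lf)$, where we may take $J_\rr=[\theta_0,\theta_1]$ and $J_\lf=[\theta_2,\omega]$. Either of the last two intervals may be absent. The functions $F,G$ solve \eqref{eq:ode} with
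\begin{equation}\label{eq:rho}
\rho_\rr=\frac{(G/s)\one_I+w\one_{J_\rr}}{1+\one_{J_\rr}},\qquad
\rho_\lf=\frac{(F/s)\one_I+\one_{J_\lf}}{1+\one_{J_\lf}},
\end{equation}
and the following conditions hold:
\begin{enumerate}
\item $x_2(0)=1-w$, $x_2(\omega)=0$, $G(0)=(1-w+c)/s$ and $F(\omega)=wc/s$.
\item $\x(t_1)=\bB(\theta_1)$ and $B_2(\theta_0)=0$, or $t_1=\omega$ if $J_\rr$ is absent.
\item $\x(t_0)=\bD(\theta_2)$, or $x_2(t_0)=0$ if $J_\lf$ is absent.
\end{enumerate}
The top edge of $K$ has length $\sigma(\{0\})=\ell(K)-\ell(N)$, and
\begin{equation}\label{eq:areaformula}
2\area(K)=\sigma(\{0\})+\int_0^\omega(\rho_\lf+w\rho_\rr)\,dt .
\end{equation}
\end{thm}

\begin{proof}
We have $\int\cos\theta\,d\sigma=\ell(K)$. By Lemma~\ref{lem:niche}, the two sides of the inequality in Lemma~\ref{lem:variation} give the same integral to $\cos\theta$. Neither has an atom at $\pm\omega$, so they are equal, and a local maximum is balanced. The same identity gives $\sigma(\{0\})$ for any balanced cap.

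For a balanced cap, $\rho_\rr=(G/s)\one_I+(w-\rho_\rr)^+\one_{J_\rr}$, so $\rho_\rr-w$ has the sign of $(G/s)\one_I-w$. Since $G$ increases, there is $\hat t\le t_1$ such that $\rho_\rr<w$ on $(0,\hat t)$ and $\rho_\rr>w$ on $(\hat t,t_1)$. The second interval contains no local maximum $0$ of $\psi_\rr$. The right tail is therefore a connected subset of the simple arc $\bB([0,\hat t])$, and so is a subarc $\bB([\theta_0,\theta_1])$. The same argument applies on the left. There $D_2$ decreases strictly to $D_2(\omega)=0$, so the interval ends at $\omega$.

This gives \eqref{eq:rho} and conditions 2 and 3. Condition 1 follows from \eqref{eq:height}, because $\bC(0)$ and $\bA(\omega)$ are the tips. By Green's formula, $2|N|=\int_{\theta<0}(h-1)\,d\mu+\int_{\theta>0}(h-w)\,d\mu$. Subtracting this from \eqref{eq:caparea} gives \eqref{eq:areaformula}.
\end{proof}

Between consecutive switching angles, \eqref{eq:ode} and \eqref{eq:rho} form a linear system with constant coefficients, so all the curves are piecewise analytic. Conversely, suppose that a cap has length measure \eqref{eq:rho} away from $0$, and that $I,J_\rr,J_\lf$ are its sets of exposed times. Then it is balanced, and we show next that it is optimal.

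\section{Concavity of the area}\label{sec:concave}

Call a cap \textbf{monotone} if $F$ and $G$ are Lipschitz, $F>0$ on $[0,\omega)$, $G$ is nondecreasing, and $G(\omega)>0$. These conditions are preserved by convex combinations of support functions, and balanced caps satisfy them by Lemma~\ref{lem:monotone}.

For a Lipschitz function $\delta$ and $0<|b-a|<\pi$, put
$$
Q_\delta(a,b)=\frac{2\delta(a)\delta(b)-(\delta(a)^2+\delta(b)^2)\cos(b-a)}{\sin(b-a)},
$$
which is antisymmetric in $a$ and $b$. For $a<b$, put
$$
E(a,b)=Q_\delta(a,b)+\int_a^b(\delta'^2-\delta^2)\,d\theta .
$$
Let $z$ be the solution of $z''+z=0$ that agrees with $\delta$ at $a$ and $b$. Then $Q_\delta(a,b)=-\int_a^b(z'^2-z^2)$. By Wirtinger's inequality, $z$ is the unique minimizer of $\int_a^b(z'^2-z^2)$ with these boundary values. Hence $E(a,b)\ge0$, with equality only if $\delta=z$ on $[a,b]$. Comparing $z$ with a function made of two such solutions gives
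\begin{equation}\label{eq:super}
E(a,b)\ge E(a,m)+E(m,b)\qquad(a<m<b).
\end{equation}
In particular, $E$ increases with the interval.

\begin{thm}\label{thm:concave}
Let $K_0,K_1$ be monotone caps, let $\delta=h_1-h_0$, and let $K_r$ be the cap with support function $h_0+r\delta$. Then for $0\le r\le1$,
$$
\area(K_r)\ge(1-r)\area(K_0)+r\area(K_1)+\frac{r(1-r)}{4}\big(E(-\omega,0)+E(0,\omega)\big).
$$
\end{thm}

\begin{proof}
Since $\delta(0)=0$, formula \eqref{eq:caparea} gives
\begin{equation}\label{eq:capsecond}
\frac{d^2}{dr^2}|K_r|=-E(-\omega,0)-E(0,\omega).
\end{equation}
Let $\Theta$ be the set of multiples of $\Delta=2^{-n}\omega$ in $(0,\omega)$. Let $N_r^\Theta$ be the part of the niche of $K_r$ formed by the wedges $W_t$ with $t\in\Theta$. These sets increase to the whole niche as $n\to\infty$, so it suffices to prove the inequality with $N_r^\Theta$ in place of the niche, for large $n$.

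\emph{Step 1: the peaks occur in order.} We claim that for large $n$, uniformly in $r$, the following holds. If $t<t'$ are in $\Theta$ and $\x(t)$ lies in none of the wedges indexed by $\Theta$, then $x_1(t)<x_1(t')$.

If $G(t)\ge0$, this follows from \eqref{eq:velocity}. If $G(t)<0$, then $t$ is bounded away from $\omega$, so $F$ is bounded below near $t$ by a positive constant. Put $\bar t=t+\Delta$ and $\bv=\x(\bar t)-\x(t)$. Then
\begin{align*}
s\,\bv\cdot\n_{\bar t}&=\int_t^{\bar t}\big(G\sin(\bar t-u)+F\sin(\omega+\bar t-u)\big)\,du,\\
s\,\bv\cdot\n_{\bar t-\omega}&=\int_t^{\bar t}\big(F\sin(\bar t-u)-G\sin(\omega-\bar t+u)\big)\,du .
\end{align*}
The first integral is positive for small $\Delta$. As $\x(t)\notin W_{\bar t}$, the second is nonpositive, which forces $G(\bar t)>0$. These two signs also show that $\bv$ is a nonzero nonnegative combination of $\tv_{\bar t}$ and $\tv_{\bar t-\omega}$. Thus $x_1(t)<x_1(\bar t)\le x_1(t')$.

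\emph{Step 2: the second derivative.} The top of $N^\Theta_r$, continued along the floor, is a polygonal graph. Let $0=\vartheta_0,\vartheta_1,\dots,\vartheta_k=0$ be the normal angles of its edges from left to right. Apart from finitely many values of $r$, this sequence is locally constant. The area $|N^\Theta_r|$ is a $C^1$ function of $r$. Indeed, its derivative is a fixed linear combination of the total edge lengths on each wall, and these are continuous because no two walls are parallel.

The edge with normal angle $\theta$ lies on the line $\p\cdot\n_\theta=g(\theta)$, where $g=h_r-w$ for $\theta>0$ and $g=h_r-1$ for $\theta\le0$. The usual formula for the area of a polygon reads $2|N_r^\Theta|=\sum_jQ_g(\vartheta_j,\vartheta_{j+1})$. Therefore
$$
\frac{d^2}{dr^2}|N^\Theta_r|=\sum_jQ_\delta(\vartheta_j,\vartheta_{j+1})
=\sum_{\vartheta_j<\vartheta_{j+1}}E(\vartheta_j,\vartheta_{j+1})-\sum_{\vartheta_j>\vartheta_{j+1}}E(\vartheta_{j+1},\vartheta_j).
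$$
The integrals in the definition of $E$ have cancelled, because the sequence returns to its starting point.

An ascent of the sequence is a concave vertex of the graph. Such a vertex is the apex of a single wedge, and there the angle jumps from $t-\omega$ to $t$. By Step 1, the parameters of these apexes from left to right satisfy $u_1<\dots<u_m$. (If there are none, the niche is empty and the bound below is trivial.) By \eqref{eq:super}, the descents contribute at most
$$
E(u_1-\omega,0)+\sum_{i=1}^{m-1}E(u_{i+1}-\omega,u_i)+E(0,u_m).
$$
Each of these intervals except the last is contained in the interval of the next ascent, and the last is contained in $[0,\omega]$. So $\frac{d^2}{dr^2}|N_r^\Theta|\ge-E(0,\omega)$. Matching each run of descents with the previous ascent instead gives the lower bound $-E(-\omega,0)$.

Averaging the two bounds and using \eqref{eq:capsecond}, we find that the second derivative of $|K_r|-|N_r^\Theta|$ is at most $-\frac12(E(-\omega,0)+E(0,\omega))$. The theorem follows.
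\end{proof}

\begin{thm}\label{thm:unique}
For a cap $K$ the following are equivalent: $K$ maximizes $\area$; $K$ is a local maximum of $\area$; $K$ is balanced. Up to horizontal translation there is exactly one such cap.
\end{thm}

\begin{proof}
Let $K_0$ be any balanced cap and let $K_1$ be a maximizer, which is balanced by Theorem~\ref{thm:odes}. It suffices to show that they are translates. We use the notation of Theorem~\ref{thm:concave}. Objects without a subscript belong to $K_0$, and $H_r$ is the height function of the niche $N_r$ of $K_r$. We first show that
\begin{equation}\label{eq:stationary}
\liminf_{r\downarrow0}\frac{|N_r|-|N|}{r}\ge\int\delta\,d\mu ,
\end{equation}
by applying Fatou's lemma to $(H_r-H)/r$. This quotient is nonnegative where $H=0$.

Let $X=x_1(t)$ with $t_0<t<t_1$. The graph of $H_r$ lies on or above the perturbed rotation path. By the implicit function theorem, the lower limit of the quotient at $X$ is at least
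$$
\frac{G\,\delta(t)+F\,\delta(t-\omega)}{s\,x_1'(t)}.
$$
Using only the wedge with parameter $t$, the quotient is at least $-C/\cos t-C/\cos(\omega-t)$ for a constant $C$. This is integrable against $s\,dX=(G\cos t+F\cos(\omega-t))\,dt$. The only case to check is $\omega=\pi/2$. There $F$ and $G$ are Lipschitz, $F(\omega)=0$, and $G(0)=0$ if $t_0=0$.

Now let $X=B_1(t)$ be on the right tail. Then $t\le t_1<\omega$, and $\bB(t)$ is at distance at least $F(t_1)>0$ from the apex. For small $r$, uniformly in $t$, the same wall therefore gives $H_r(X)\ge H(X)+r\delta(t)/\cos t$. Here $|dX|=(w-\rho_\rr)\cos t\,dt$. The left tail is similar, and \eqref{eq:stationary} follows.

The derivative of $|K_r|$ at $r=0$ is $\int\delta\,d\sigma$, which equals $\int\delta\,d\mu$ because $\delta(0)=0$. Hence $\area(K_r)\le\area(K_0)+o(r)$. Theorem~\ref{thm:concave} now gives
$$
\area(K_1)-\area(K_0)+\tfrac14\big(E(-\omega,0)+E(0,\omega)\big)\le0 .
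$$
So $K_0$ is a maximizer, and $\delta$ is a multiple of $\sin\theta$ on each side of $0$. After a translation, and an exchange of the two caps if necessary, $\delta=a|\sin\theta|$ with $a\ge0$.

Passing from $K_0$ to $K_1$ then increases both $\ell(K)$ and $\sigma(\{0\})$ by $2a$. By Theorem~\ref{thm:odes}, $\ell(N)$ is unchanged. But the trace of every wedge on the floor grows by $a$ at each end, so $\ell(N)$ increases by at least $2a$. Thus $a=0$.
\end{proof}

\section{From caps to sofas}

It remains to relate $\area$ to actual sofas. We begin with the construction.

\begin{lem}\label{lem:sofa}
If $K$ is balanced, then $\Sigma=K\setminus N$ is a sofa of area $\area(K)$, and $\Sigma$ is the closure of its interior.
\end{lem}

\begin{proof}
Follow the graph of $H$ from the left tip $\bP$ to the right tip. By Lemma~\ref{lem:niche}, \eqref{eq:velocity} and Theorem~\ref{thm:odes}, each point on the way has the form $\p=\bP+\int\tv_\theta\,d\nu$ with $0\le\nu\le\sigma$. For $|\phi|\le\omega$, therefore,
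$$
\p\cdot\n_\phi=\bP\cdot\n_\phi+\int\sin(\phi-\theta)\,d\nu\le\bP\cdot\n_\phi+\int_{\theta<\phi}\sin(\phi-\theta)\,d\sigma=h(\phi).
$$
So $N\subset K$, and $\Sigma$ is the region between two continuous graphs. It is compact and connected, with area $\area(K)$.

The two graphs agree on no interval. On the floor this is clear. The tails contain no segments and are convex, whereas the top is concave. At an interior point of the core, $\nu$ charges positive angles and $\sigma-\nu$ charges negative ones, so the inequality above is strict for all $\phi$. Hence $\Sigma$ is the closure of its interior.

Finally, $\Sigma$ lies in the hallway with inner corner $\x(t)$ for every $t\in[0,\omega]$. It lies in the narrow arm for $t=\omega$ and in the wide arm for $t=0$.
\end{proof}

To rule out other motions we need rough lower bounds.

\begin{lem}\label{lem:lower}
We have $M\ge2/s$, $M>w/s$ and $M>\sqrt{1+w^2}$. If $w\ge\sqrt2$, then also $M>w^2/\sqrt{w^2-1}$.
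\end{lem}

\begin{proof}
Following Hammersley, take $h(\theta)=1+a|\sin\theta|$. The cap has area $2a+\omega+\cot\omega$. Its niche lies in a circular segment of area $a^2(\omega-sc)/s^2$. Optimizing over $a$ gives
$$
M\ge(\omega+\cot\omega)+\frac{s^2}{\omega-sc}\ge\frac2s .
$$
The last step holds because the product of the two terms is at least $1/s^2$, which reduces to $sc\ge\omega c^2$.

Next take the cap defined by $0\le p_2\le1$, by $\p\cdot\n_\theta\le1$ for $-\omega\le\theta\le0$, and by $\p\cdot\n_\theta\le w$ for $0\le\theta\le\omega$. Its niche is empty. If $wc\ge1$, its area is $w/s+\omega/2$. In all cases its area is at least
$$
\frac\pi4+\int_0^1\sqrt{w^2-y^2}\,dy\ge\frac\pi4+w-\frac{w-\sqrt{w^2-1}}3 .
$$
For $w\ge\sqrt2$ this exceeds $w+0.6$. On that range $w^2/\sqrt{w^2-1}-w$ decreases from $2-\sqrt2<0.6$, which proves the last assertion.

If $wc<1$, then $w/s<2/s$ for $w<2$, and $w/s<w^2/\sqrt{w^2-1}$ for $w\ge2$. So $M>w/s$ in all cases. Similarly, $\sqrt{1+w^2}$ is less than $2$ for $w<\sqrt2$, and less than $w^2/\sqrt{w^2-1}$ otherwise.
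\end{proof}

\begin{lem}\label{lem:reduction}
If $S$ is a sofa with $|S|\ge M$, then there is a cap $K$ with $N\subset K$ such that, after a rigid motion, $S\subset K\setminus N$.
\end{lem}

\begin{proof}
Place $S$ in its initial orientation, with its highest point at height $1$. Then $S\subset\{0\le p_2\le1\}$. Let $h$ be its support function and $K$ the corresponding cap.

If $S$ fits in the hallway with parameter $t\in[0,\omega]$, then it misses $W_t$. If $S$ misses $W_t$, then by \eqref{eq:shadow} and connectedness each point of $W_t$ above the floor lies vertically below a point of $S$, and hence in $K$. It therefore suffices to show that $S$ misses every wedge.

During the motion $t$ varies continuously from $\omega$ to a final value $\gamma$. If $\gamma\le0$ we are done, so let $\gamma>0$. The set $S$ lies in a strip of width $w$ with normal $\n_\gamma$, and so $|S|\le w/|\sin\gamma|$.

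\medskip\noindent\textbf{Case 1:} $\gamma\ge\omega$. Choose $\bar t\in(\omega,\pi)$ with $w/\sin\bar t=1/\sin(\bar t-\omega)$, and call this common value $d$. Then $d^2=w^2+(1-wc)^2/s^2$. So $d\le w/s$ if $wc\ge1$, and $d\le\sqrt{1+w^2}$ otherwise. In position $\bar t$ the hallway meets every horizontal line in a segment of length $d$. Thus $|S|\le d$ if $\gamma\ge\bar t$. If $\gamma\le\bar t$, then $|S|\le w/\sin\gamma\le\max(w/s,d)$. Both contradict Lemma~\ref{lem:lower}.

\medskip
Now let $0<\gamma<\omega$. Then $S$ misses $W_t$ for $t\ge\gamma$, and $S$ lies above the line $b=\{\p\cdot\n_\gamma=h(\gamma)-w\}$. The two strips containing $S$ meet in a parallelogram. Let $\bo$ be its vertex on $b$ and the floor, and let $\bo'$ be the opposite vertex. For $0\le t\le\gamma$, a point $\p\in W_t$ satisfies $(\bo'-\p)\cdot\n_t>w$. On the other hand, a point $\p$ on or above both $b$ and the floor satisfies
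\begin{equation}\label{eq:diag}
(\bo'-\p)\cdot\n_t\le(\bo'-\bo)\cdot\n_t=\frac{\sin(\gamma-t)+w\sin t}{\sin\gamma}.
\end{equation}

\medskip\noindent\textbf{Case 2:} $w\cos\gamma\ge1$. The right side of \eqref{eq:diag} increases to $w$ on $[0,\gamma]$, so $S$ misses the remaining wedges as well.

\medskip\noindent\textbf{Case 3:} $w\cos\gamma<1$. We show that this is impossible. If $\gamma>\pi/4$, then $|S|<2$ for $w\le\sqrt2$, and $|S|<w^2/\sqrt{w^2-1}$ for $w\ge\sqrt2$. If $\omega/2\le\gamma\le\pi/4$, then $|S|<2/\sin2\gamma\le2/s$. By Lemma~\ref{lem:lower}, therefore, $\gamma<\omega/2$. In particular $w^2<2$.

The vector $\bo'-\bo$ has direction $\n_{\gamma-\eps}$ and length $w/\cos\eps=1/\cos(\gamma-\eps)$, for some $0<\eps\le\gamma/2$. Let $\Omega$ be the set of points on or above both $b$ and the floor that satisfy $(\bo'-\p)\cdot\n_t>w$ for some $t\in(0,\gamma)$. By \eqref{eq:diag}, $\Omega$ lies between the circle of radius $w$ about $\bo'$ and the two tangents to it from $\bo$. Hence
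$$
|\Omega|\le w^2(\tan\eps-\eps)\le\tfrac13w^2\tan^3\eps .
$$

Let $\hat K\supset K$ be the cap obtained by dropping the constraints with $\theta<\gamma-\omega$. From now on the wedges are those of $\hat K$, and its niche is $\hat N$. The wedges with $t\ge\gamma$ and the lines of all right walls are unchanged. Let $a$ be the supporting line with normal $\n_{\gamma-\omega}$. It meets the floor at the left tip $\bP$ of $\hat K$, and it meets the line $p_2=1$ at a point $\bV$. Between these points it touches $S$.

For $t\ge\gamma$ we have $h(t-\omega)\le\bV\cdot\n_{t-\omega}$, so the part of $W_t$ above the floor lies to the right of $\bV$. For $t\le\gamma$,
$$
\psi_\lf\big(t,\bP+(X,Y)\big)=X\sin(\omega-t)-Y\cos(\omega-t)-1 .
$$
This is nonpositive for $X\le1/s$ and $Y\ge0$. It is also negative on the segment $\bP\bV$, where it equals $Y\sin(\gamma-t)/\sin(\omega-\gamma)-1$.

Consider a point on or above the floor whose abscissa is at most the greatest abscissa of $S$. It belongs to $\hat K$ if it lies below $a$ and to the left of a contact point of $a$ with $S$. It also belongs to $\hat K$ if it lies below $b$ and to the right of that contact point. It follows that $\hat N\setminus\Omega\subset\hat K$, and this set is disjoint from $S$.

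Let $T$ be the triangle with its base on the floor and its other sides parallel to $a$ and $b$, whose base starts at $\bP$ and has length
$$
\beta=\min\big(\cot(\omega-\gamma)-\tan(\gamma-\eps),\ 1/s\big).
$$
Since $V_1-P_1=\cot(\omega-\gamma)$ and $V_1\le o_1'=o_1+\tan(\gamma-\eps)$, the triangle lies below $a$ and $b$ and to the left of $\bV$. By the preceding two paragraphs, $T\subset\hat K\setminus\hat N$. Also $T$ meets $S$ in a null set. Therefore
\begin{equation}\label{eq:gain}
|S|+|T|\le|\hat K|-|\hat N\setminus\Omega|\le M+|\Omega|.
\end{equation}

Now $|T|=\frac12\beta^2/(\cot(\omega-\gamma)+\cot\gamma)$. If $\beta=1/s$, then
$$
|T|=\frac{\sin\gamma\,\sin(\omega-\gamma)}{2s^3}\ge\frac{\sin\gamma}4>\frac23\tan^3\frac\gamma2\ge|\Omega|.
$$
Otherwise $|T|$ is an increasing function of $\cot(\omega-\gamma)$, which is at least $\tan\gamma$. Since $\tan\gamma-\tan(\gamma-\eps)=w\tan\eps/\cos\gamma$, we get
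$$
|T|\ge\tfrac12w^2\tan^2\eps\,\tan\gamma>|\Omega|.
$$
In both cases \eqref{eq:gain} gives $|S|<M$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:unique} and Lemma~\ref{lem:sofa}, the balanced cap gives a sofa $\Sigma$ of area $M$. Let $S$ be any sofa with $|S|\ge M$. By Lemma~\ref{lem:reduction}, $S\subset K\setminus N$ for a cap $K$ with $|S|\le\area(K)\le M$. So $K$ is the balanced cap, and $S$ is a closed subset of $\Sigma$ of full measure. Since $\Sigma$ is the closure of its interior, $S=\Sigma$. The description of the boundary is Theorem~\ref{thm:odes}.
\end{proof}

\section{An exact solution for the right-angled corner}

To find the optimal sofa it now suffices to exhibit one balanced cap. Let $\omega=\pi/2$ and $u=\pi/2-t$.

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
On $(0,\pi/2]$ consider the function
$$
\kappa(\alpha)=\frac{(1-\cos\alpha)(\sin\alpha-\alpha\cos\alpha)}{\alpha-\sin\alpha}.
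$$
The logarithmic derivatives of the two factors in the numerator exceed $1/\alpha$ and $2/\alpha$, and that of the denominator is at most $3/\alpha$. So $\kappa$ increases. Since $\kappa(0+)=0$ and $\kappa(1.1)=1.02\ldots$, the root $\alpha_*$ is unique and less than $1.1$. The condition $w\ge w_*$ is thus equivalent to
\begin{equation}\label{eq:notailleft}
w(\alpha-\sin\alpha)\ge1-\cos\alpha .
\end{equation}
As $\cot\alpha\le1/\alpha-\alpha/3$ and $1/w\le\alpha^3/3$, it also implies
\begin{equation}\label{eq:notailright}
\frac{\cot\alpha+\alpha}{w}\le\frac{\alpha^2}3+\frac{2\alpha^4}9<1 .
\end{equation}

Put $t_0=\pi/2-\alpha$. The curve $\bA$ in \eqref{eq:closed} runs from $(\csc\alpha,1)$ down to the floor, and $\bC$ runs from the floor up to $(-w,1)$. Together with a top edge of length $w+\csc\alpha$ they bound a cap. For $t<t_0$ this cap has $\rho_\rr=\rho_\lf=0$. For $t>t_0$, direct substitution shows that its rotation path is the curve $\x$ in \eqref{eq:closed}, and that
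$$
\rho_\lf=F=wu,\qquad\rho_\rr=G=\cot\alpha+\alpha-u .
$$
As in Lemma~\ref{lem:niche}, $\Gamma=\x([t_0,\pi/2])$ is a concave graph with both ends on the floor. On $[0,t_0]$ we have $F'\le0\le G'$, so $x_2'=F\cos t-G\sin t\ge x_2'(t_0)>0$. The wedges with $t<t_0$ therefore lie below the floor.

We show that the remaining wedges meet the floor between the ends of $\Gamma$. As a function of $u\in[0,\alpha]$, $\psi=\psi_\rr(t,\x(\pi/2))$ satisfies $\psi(0)=\psi'(0)=0$. Also $\psi''+\psi=\rho_\rr-w\le0$ by \eqref{eq:notailright}. Hence $\psi\le0$.

Next, $\psi=\psi_\lf(t,\x(t_0))$ satisfies $\psi(0)=\psi(\alpha)=0$ and $\psi''+\psi=wu-1$. By \eqref{eq:notailleft},
$$
\psi'(0)=-\frac{w(\alpha-\sin\alpha)-(1-\cos\alpha)}{\sin\alpha}\le0 .
$$
So $\psi\le0$ on $[0,1/w]$, where $\psi''+\psi\le0$. On $[1/w,\alpha]$ we have $\psi''+\psi\ge0$, and $\psi\le0$ at both ends. The maximum principle gives $\psi\le0$ there too.

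Above the floor, each wedge is thus a triangle inside the convex region under $\Gamma$, and this region is the niche. So $I=[t_0,\pi/2]$, there are no tails, and the cap is balanced. By Theorems~\ref{thm:main} and~\ref{thm:unique} it gives the optimal sofa. Finally, \eqref{eq:areaformula} and the identity $\csc\alpha=w-w\alpha\cot\alpha$ give
$$
2M=w+\csc\alpha+\frac{w\alpha^2}2+w\Big(\alpha\cot\alpha+\frac{\alpha^2}2\Big)=2w+w\alpha^2 . \qedhere
$$
\end{proof}

The threshold $w_*$ is sharp. If there are no tails, Theorem~\ref{thm:odes} forces the cap \eqref{eq:closed}. For $w<w_*$ the derivative $\psi'(0)$ above is positive, so $\x(t_0)$ is not exposed. Hence the optimal sofa has at least one tail whenever $1\le w<w_*$. When it has only the left tail, say with $J_\lf=[\pi/2-m,\pi/2]$ and $t_0=\pi/2-\alpha$, we still have $F=wu$ on the core. The two angles then satisfy
$$
\int_m^\alpha(wu-1)\sin(\alpha-u)\,du=0,\qquad
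w(\sin\alpha-\alpha\cos\alpha)+\frac12\int_0^m(1-wu)\sin u\,du=1 .
$$

\section{Open problems}

The following questions remain.

\begin{enumerate}
\item Determine the regions of the $(w,\omega)$ plane in which each tail is present, and the order of the five switching angles in each region.

\item Solve the problem for unequal arms meeting at an acute angle. The computations in \cite{he} indicate that rotation in the opposite direction must then be taken into account.

\item Is $\area$ concave on the set of all caps? Monotonicity entered the proof of Theorem~\ref{thm:concave} only to put the peaks of the niche in order.

\item In a three-dimensional hallway with a rectangular cross-section and one corner, can a body that tilts as it turns have a larger volume than the prism over the optimal planar sofa?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{baek-conditional} J.~Baek. A conditional upper bound for the moving sofa problem. arXiv:2406.10725, 2024.

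\bibitem{baek} J.~Baek. Optimality of Gerver's sofa. arXiv:2411.19826, 2024.

\bibitem{federer} H.~Federer. \textit{Geometric Measure Theory}. Springer, 1969.

\bibitem{gerver} J.~L.~Gerver. On moving a sofa around a corner. \textit{Geom. Dedicata} 42 (1992), 267--283.

\bibitem{hammersley} J.~M.~Hammersley. On the enfeeblement of mathematical skills by ``Modern Mathematics'' and by similar soft intellectual trash in schools and universities. \textit{Bull. Inst. Math. Appl.} 4 (1968), 66--85.

\bibitem{he} X.~He. A gas-driven algorithm for variants of the moving sofa problem. arXiv:2608.11206, 2026.

\bibitem{kallus-romik} Y.~Kallus and D.~Romik. Improved upper bounds in the moving sofa problem. \textit{Adv. Math.} 340 (2018), 960--982.

\bibitem{moser} L.~Moser. Problem 66-11: Moving furniture through a hallway. \textit{SIAM Rev.} 8 (1966), 381.

\bibitem{mushkarov-nikolov} O.~Mushkarov and N.~Nikolov. Moving rectangular sofas in planar and spatial corridors. arXiv:2604.01174, 2026.

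\bibitem{romik} D.~Romik. Differential equations and exact solutions in the moving sofa problem. \textit{Exp. Math.} 27 (2018), 316--330.

\bibitem{schneider} R.~Schneider. \textit{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed. Cambridge University Press, 2014.

\bibitem{trela} D.~Trela. Certified geometry and admissible motion of Gerver's sofa. arXiv:2610.13955, 2026.

\end{thebibliography}

\end{document}
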